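\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Density of closed constant mean curvature surfaces]{Closed surfaces are dense among all constant mean curvature surfaces in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Surfaces of non--zero constant mean curvature in $\R^3$ depend locally on arbitrary analytic functions, but closed ones are hard to find. By the theorems of Hopf and Alexandrov, a closed example which has genus zero or is embedded is a round sphere. The first tori were found by Wente \cite{Wente}. All tori are now described by the spectral curve of their associated family of flat connections $\nabla^\mu$ \cite{PS,Hitchin,Bobenko}, and Carberry, Leschke and Pedit \cite{CLP} interpreted the points of this curve as closed Darboux transforms.

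As is pointed out in \cite{CLP}, closing problems are much less accessible on surfaces of more complicated topology, where the holonomy need not be abelian. Closed examples of higher genus have been obtained by gluing spheres, Delaunay surfaces, surfaces with Delaunay ends or Wente tori in special configurations \cite{Kap91,Kap95,JP}. These constructions leave a basic question open: does closing up restrict the geometry of a constant mean curvature surface at all? In other words, which surfaces are limits of closed ones? For tori, the closure of the set of spectral curves of a given genus was studied by Carberry and Schmidt \cite{CS}, and minimal blow--up limits by Carberry, Klein and Schmidt \cite{CKS}.

We answer the question completely when the genus is left free. Throughout, CMC means $H=1$.

\begin{theorem*}
Let $f\colon\Sigma\to\R^3$ be a CMC immersion of a surface without closed components, and let $C\subset\Sigma$ be compact. Then there are CMC immersions $f_j\colon M_j\to\R^3$ of closed connected surfaces, and embeddings $\iota_j$ of a neighbourhood of $C$ into $M_j$, such that $f_j\circ\iota_j\to f$ smoothly.
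\end{theorem*}

Nothing is assumed about the topology, umbilics, forces, symmetries or Jacobi fields of $f$. The theorem follows from a stronger statement, Theorem~\ref{thm:main}: \emph{every} closed oriented immersed surface, once small discs have been removed, is $C^1$--close to part of a closed CMC surface. It also follows that every oriented minimal surface is a blow--up limit of closed CMC surfaces.

The proof is analytic and has three steps. First we regard $H-1$ on an arbitrary closed surface as a load, and support it by a large number of thin Delaunay ends. Secondly we add finitely many further ends, after which the forces of the ends can be varied freely subject only to balancing. This removes the nondegeneracy hypothesis on which gluing constructions usually depend, and it rests on a concavity property of the equation $H=1$ in terms of the support function. Thirdly we join all the ends by a large framework of Delaunay surfaces in equilibrium.

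Several of our tools have a history. Balanced graphs of spheres and Delaunay pieces are due to Kapouleas \cite{Kap90,Kap91}, and the balancing formula to Korevaar, Kusner and Solomon \cite{KKS}. The linear and moduli theory in Sections~\ref{sec:del} and~\ref{sec:bodies} is a version of that in \cite{KMP,MP}. Mazzeo, Pacard and Pollack \cite{MPP} attach one thin end to a nondegenerate CMC surface. Ratzkin \cite{Ratzkin} and Jleli and Pacard \cite{JP} glue nondegenerate surfaces end to end. These are the closest earlier works. The collective effect of many small holes is familiar from homogenisation \cite{CM} and from doubling constructions \cite{Kap17}. Runge theorems for open minimal surfaces are treated in \cite{AFL}, and density of compact solutions was proved by Labourie \cite{Labourie} for convex surfaces of constant extrinsic curvature in negatively curved manifolds.

\section{Delaunay surfaces}\label{sec:del}

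The unit normal $N$ of an immersion $X$ satisfies $\Delta X=-2HN$, so it points outwards on the unit sphere. We write $J=\Delta+|A|^2$ for the Jacobi operator. A variation $Y$ of a CMC surface changes $H$ by $-\frac12J\ip YN$. On any closed oriented surface and for any Killing field $K$,
\begin{equation}\label{eq:killing}
\int (H-1)\ip KN\,dA=0 .
\end{equation}
We work with surfaces of class $W^{2,12}\subset C^{1,5/6}$. They are smooth where they are CMC. Since $H$ is quasilinear, it passes to weak $W^{2,12}$ limits.

For small $t\neq0$ the Delaunay surface of \emph{weight} $t$ is the conformal immersion $D_t(s,\theta)=(\rho(s)e^{i\theta},\zeta(s))$, where $\rho$ is periodic and non--constant with a minimum at $s=0$, and
\[
\zeta'=\rho^2+t,\qquad \rho'^2+\zeta'^2=\rho^2,\qquad \zeta(0)=0 .
\]
It is an unduloid for $t>0$ and a nodoid for $t<0$. Its normal is $N_t=(\zeta'e^{i\theta},-\rho')/\rho$ and its principal curvatures are $1\pm t/\rho^2$. Hence
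\[
L_t:=\rho^2J=\partial_s^2+\partial_\theta^2+V,\qquad 0\le V=2\rho^2+2t^2/\rho^2\le 2-4t .
\]
The normal of a nodoid takes every value other than $\pm e_3$ at points of non--zero Gauss curvature.

Put $\rho_+=\frac12(1+\sqrt{1-4t})$, and let $\mathbf K,\mathbf E$ be the complete elliptic integrals with complementary modulus $|t|/\rho_+^2$. Then $\rho=\rho_+\operatorname{dn}(\rho_+s+\mathbf K)$ has period $T(t)=2\mathbf K/\rho_+$, and the translation period is $P(t)=2\rho_+\mathbf E+2t\mathbf K/\rho_+$. The standard expansions of $\mathbf K$ and $\mathbf E$ give
\begin{equation}\label{eq:period}
P(t)\to2,\qquad P'(t)=2\log(1/|t|)+O(1)\qquad (t\to0).
\end{equation}
Fix $t_0\le10^{-3}$ such that $P,P'>0$ for $0<|t|<t_0$. All weights will lie in this range.

Because $|\rho'|\le\rho$, the surface $D_t$ has uniformly bounded geometry on every band $s_1\le s\le s_1+1$ after rescaling by $1/\rho(s_1)$. We will use the following consequence.
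\begin{itemize}
\item[(U)] If $\rho^{-1}\|dY\|_{W^{1,12}}$ is small on such a band, then $\rho^2$ times the Jacobi operator, and $\rho^2$ times the linearised mean curvature, of $D_t+Y$ are close to those of $D_t$, uniformly in $t$ and in the band.
\end{itemize}

On a half cylinder $s\geq s_0$ let $A_j$ be the band $j\le s-s_0\le j+1$. Let $W^{l,q}_\alpha$ be the space with norm $\sup_je^{\alpha j}\|w\|_{W^{l,q}(A_j)}$, and put $L^q_\alpha=W^{0,q}_\alpha$. Let $\Pi$ project onto the Fourier modes $e^{im\theta}$ with $|m|\ge2$.

\begin{lemma}\label{lem:linear}
Let $1<q<\infty$ and $\frac65\le\alpha\le\frac75$. Then $w\mapsto(L_tw,\Pi w(s_0,\cdot))$ is an isomorphism
\[
W^{2,q}_\alpha\to L^q_\alpha\times\Pi W^{2-1/q,q}(S^1),
\]
with inverse bounded independently of $t,s_0,\alpha$. The same holds for any operator which on every $A_j$ is sufficiently close to $L_t$ as a map $W^{2,q}\to L^q$.
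\end{lemma}

\begin{proof}
For $|m|\le1$, a solution of $w''=(m^2-V)w$ satisfies
\[
\Bigl|\frac d{ds}|(w,w')|\Bigr|\le\tfrac12|1+m^2-V|\,|(w,w')|\le|(w,w')| .
\]
So the propagator is bounded by $e^{|s-s'|}$. As $\alpha>1$, integration from infinity gives the unique solution in these modes, with a uniform bound.

In the other modes we may assume zero boundary values. If $\psi(s)$ is bounded with $|\psi'|\le1.41$, then $V+\psi'^2<3.995$, and so
\[
-\int e^{2\psi}wL_tw=\int|\nabla(e^\psi w)|^2-(V+\psi'^2)e^{2\psi}w^2\ge c\|e^\psi w\|^2_{W^{1,2}} .
\]
This gives existence and uniqueness in $W^{1,2}$. With local elliptic estimates it also shows that a source supported in $A_l$ produces a solution on $A_j$ of relative size at most $Ce^{-1.41|j-l|}$. Now sum over $l$. The last assertion follows from the Neumann series.
\end{proof}

Let $E_t$ be the six--dimensional space of solutions of $L_tw=0$ in the modes $|m|\le1$. It is spanned by the normal parts of three translations, two tilts of the axis and the change of weight, whose Cauchy data at $s=0$ are independent. These fields grow at most linearly. The Wronskian $\int(\varphi\psi_s-\psi\varphi_s)\,d\theta$ is nondegenerate on $E_t$ and vanishes on pairs of translations.

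\section{Surfaces with Delaunay ends}\label{sec:bodies}

For $z=(t,d,b)$ with $d\in S^2$ and $b\in\R^3$ put $D_z=b+R_dD_t$, where $R_d$ is a rotation taking $e_3$ to $d$, locally smooth in $d$. A \emph{Delaunay end} with \emph{direction} $d$ and \emph{force} $F=td$ is the normal graph of a function $w\in W^{2,12}_{4/3}$ over a half cylinder $s\ge s_0$ of $D_z$. Locally $F$ determines $t$ and $d$.

\begin{definition}
A \emph{body} is a connected CMC surface without boundary consisting of a compact part and $n\ge0$ Delaunay ends.
\end{definition}

On an end of a body, $w$ solves a linear equation whose operator tends to $L_t$. By Lemma~\ref{lem:linear}, decay at one rate in $[\frac65,\frac75]$ therefore implies decay at all of them, with bounds. The same applies to Jacobi fields. For a surface with Delaunay ends and $H-1$ of compact support, the divergence theorem and $\zeta'-\rho^2=t$ give
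\begin{equation}\label{eq:flux}
\pi\sum_iF_i=-\int(H-1)N\,dA .
\end{equation}
In particular the forces of a body are \emph{balanced}: they sum to zero.

Let $S$ be a body with immersion $X$, end data $z^0=(z_i^0)$ and graph functions $w_i$. For $z_i$ near $z_i^0$, rescale $s$ on $D_{z_i}$ so that its period remains $T(t_i^0)$. Define
\[
X(z,u)=\begin{cases}X+uN&\text{on a large compact \emph{core},}\\ D_{z_i}+(w_i+u)N_{z_i}&\text{far out on the $i$th end,}\end{cases}
\]
and interpolate with a fixed cut--off function. By periodicity, $(z,u)\mapsto H(X(z,u))-1$ is a smooth map from a neighbourhood of $(z^0,0)$ in $\R^{6n}\times W^{2,12}_{4/3}(S)$ to $L^{12}_{4/3}(S)$. In terms of the normal part of a variation, its derivative at $(z^0,0)$ is $-\frac12J$. This acts on the space $\D$ of functions which on each end are an element of $E_{t_i}$ plus an element of $W^{2,12}_{4/3}$.

Variations which fix the forces form the subspace $\D_0\subset\D$ on which the asymptotic parts are translations. Put $\K=\ker J\cap\D_0$. It contains the three--dimensional space of \emph{translation fields} $\ip aN$.

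The operator $J\colon\D_0\to L^{12}_{4/3}$ is Fredholm of index zero. To see this, cut $S$ along circles far out on the ends; the index is the sum of the indices of the resulting Dirichlet problems. The compact part contributes zero. So does each end, since its problem arises from Lemma~\ref{lem:linear} by adding three unknowns and three conditions. For $\varphi,\psi\in\D$, Green's formula expresses $\int\varphi J\psi-\psi J\varphi$ as the sum of the Wronskians of the asymptotic parts. Hence
\begin{equation}\label{eq:range}
J\D_0=\K^\perp .
\end{equation}
These statements hold with any exponent $1<q<\infty$ in place of $12$.

\begin{definition}
A body is \emph{regular} if it has no non--zero Jacobi field in $W^{2,12}_{4/3}$. It is \emph{firm} if $\K$ consists of the translation fields.
\end{definition}

The unit sphere is firm.

\begin{lemma}\label{lem:moduli}
The bodies $X(z,u)$ near a regular body form a manifold of dimension $3n$, and they are all regular. At each of them $\K$ is the kernel of the derivative of the force map $F=(F_1,\dots,F_n)$. Such a body is firm exactly when it is a regular point of $F$, viewed as a map to the $(3n-3)$--dimensional space of balanced forces.
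\end{lemma}

\begin{proof}
By Green's formula, $\varphi\in\K$ is orthogonal to $J\D$ exactly when its asymptotic parts vanish. So by \eqref{eq:range} regularity is equivalent to surjectivity of $J$ on $\D$, which is an open condition. The index on $\D$ is $3n$. The rest follows from the implicit function theorem and the definition of $\D_0$.
\end{proof}

Now let $S$ be any body, with forces $F^0$. Fix a bump function $\chi\ge0$ with small support in the core. By unique continuation, $\int\chi\varphi\psi$ is an inner product on $\K$.

\begin{lemma}\label{lem:source}
For $(F,y,h)$ near $(F^0,0,0)$ in $\R^{3n}\times\K\times L^{12}_{4/3}$ there are a locally unique immersion $X[F,y,h]=X(z,u)$ with forces $F$, and $c=c[F,y,h]\in\K$, such that
\[
H=1+h+\chi c,\qquad \int\chi(u-y)\varphi=0\quad\text{for all }\varphi\in\K .
\]
They depend smoothly on $(F,y,h)$, and weakly continuously on sources $h$ supported in a fixed compact set. With $q=\frac{13}{12}$,
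\begin{equation}\label{eq:taylor}
c[F,y,h]=c[F,y,0]+\partial_hc[F,y,0]\,h+O\bigl(\|h\|_{L^{12}_{4/3}}\|h\|_{L^q_{4/3}}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:range} the linearisation in the unknowns $\xi=(b,u,c)$ is invertible, so the implicit function theorem applies. Weak continuity follows from local uniqueness.

The linearisation $\mathcal L$ at the smooth solution for $h=0$ is uniformly invertible for the exponent $q$ as well. If $\xi'$ is the difference of the solutions for $h$ and for $0$, quasilinearity gives
\[
\|\mathcal L\xi'-h\|_q\le C\|\xi'\|_{2,12}\|\xi'\|_{2,q}
\]
in the weighted norms. Since $\|\xi'\|_{2,12}\le C\|h\|_{12}$ is small, we obtain first $\|\xi'\|_{2,q}\le C\|h\|_q$ and then \eqref{eq:taylor}.
\end{proof}

\section{Replacing mean curvature by Delaunay ends}

Our basic operation exchanges a small bump of excess mean curvature for an end. Fix a radial cut--off function $\eta$ on $\R^2$ with $\eta=1$ for $|x|\le\frac12$ and $\eta=0$ for $|x|\ge\frac34$. On $\R^2\setminus\{0\}$ put $k_0=-\frac12\Delta(\eta\log|x|)$, so that $\int k_0=\pi$.

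\begin{lemma}\label{lem:surgery}
Fix $\Lambda$ and let $\ep$ be sufficiently small. Suppose that near a point $p$ a surface $X$ is the graph of $v$ over the disc $B_\ep$ in its tangent plane at $p$, and that
\[
\|\nabla^2v\|_{L^{12}(B_\ep)}\le\Lambda,\qquad \|H\|_{C^{0,1/2}(B_{\ep/4})}\le\Lambda,\qquad 0<|t|\le\Lambda\ep^2 .
\]
Then the part over $B_{3\ep/4}$ can be replaced by a half cylinder which is a Delaunay end of weight $t$ and direction $N(p)$, and there is a function $k$ supported in $\frac\ep2\le|x|\le\frac{3\ep}4$, with the following properties.
\begin{enumerate}
\item If $X$ has $H=1+k$ over $B_\ep$, then the new surface is CMC inside the curve $|x|=\ep$.
\item $\|k-t\ep^{-2}k_0(\cdot/\ep)\|_{L^{12}}\le C\ep^{1/3}$. In particular $\int k=\pi t+O(\ep^{13/6})$.
\item Over $\ep^{5/4}\le|x|\le\ep$ the new surface is a graph whose $C^1$ distance from $v$ is $o(1)$ as $\ep\to0$.
\item If for $t=0$ we change nothing and put $k=0$, then $k$ depends continuously on $(t,v)$ for the weak topologies of $L^{12}$ and $W^{2,12}$.
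\end{enumerate}
The constants depend only on $\Lambda$.
\end{lemma}

\begin{proof}
Take $X(p)=0$ and $N(p)=e_3$, and put
\[
M=\ep^{-1/6},\qquad r_1=|t|^{3/4},\qquad \ell=-t\log(|x|/\ep).
\]
Interior estimates give $|\nabla^2v|\le CM$ on $B_{\ep/8}$. Thus $|\nabla v|\le CM|x|$ on $B_\ep$, and the $L^{12}$ mean of $\nabla^2v$ over each dyadic annulus is at most $CM$. Bounds involving $\nabla^2v$ below are meant in this mean sense.

Choose $s_0\in(-T/2,0)$ with $\rho(s_0)=\ep$. On the sheet $s_0\le s<0$ we use $x=\rho e^{i\theta}$ as coordinate. There $d\zeta/d\rho=-a/\sqrt{1-a^2}$ with $a=\rho+t/\rho$. Translate $D_t$ vertically so that $\zeta=\ell$ at $\rho=r_1$. Since $|t|^3\le\rho^4$ for $\rho\ge r_1$, we get
\[
|\nabla^l(\zeta-\ell)|\le C\rho^{2-l}\qquad(r_1\le\rho\le\ep,\ l=0,1,2).
\]
Let $\beta$ be a cut--off function which is $1$ on this sheet for $\rho\ge2r_1$, and vanishes from $\rho=r_1$ onwards along the whole half cylinder. Put
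\[
X_0=D_t+\beta(v+\ell-\zeta)e_3,\quad e=\beta e_3+(1-\beta)N_t,\quad H_*=1+\beta(H(v)-1).
\]
We solve $H(X_0+we)=H_*$ with $\Pi w(s_0,\cdot)=0$.

The error $H(X_0)-H_*$ vanishes from $\rho=r_1$ onwards, and is $O(M)$ for $r_1\le\rho\le2r_1$. For a graph, $-2H(v)=\Delta v+B(\nabla v)\nabla^2v$ with $B$ vanishing to second order at $0$. As $\ell$ is harmonic, the error for $\rho\ge2r_1$ is at most
\[
C\Bigl(M\rho+\frac{|t|}\rho\Bigr)^2\frac{|t|}{\rho^2}+C\Bigl(M\rho+\frac{|t|}\rho\Bigr)\frac{|t|}\rho M\le C\Bigl(M^2|t|+\frac{|t|^3}{\rho^4}\Bigr).
\]

Use the norms of Lemma~\ref{lem:linear} with $q=12$ and $\alpha=\frac43$, multiplied by $\ep^{-4/3}$. On $A_j$ we have $\ep e^{-j}\le C\rho$, and the two sides are comparable on the support of the error. So the norm of $\rho^2(H(X_0)-H_*)$ is at most
\[
C\bigl(Mr_1^{2/3}+M^2|t|\ep^{2/3}+|t|^3r_1^{-10/3}\bigr)\le CM|t|^{1/2}\le C\ep^{5/6}.
\]
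For $\|w\|\le1$, the field $X_0+we-D_t$ has $W^{2,12}$ norm $O(\ep^{1/3}\rho)$ on each band. Also $e-N_t=O(\ep^{1/2})$ together with its derivatives. By (U), the derivative of $w\mapsto-2\rho^2H(X_0+we)$ on this ball is $L_t+o(1)$. Lemma~\ref{lem:linear} and the contraction principle give a unique solution in the ball, and $\|w\|\le CM|t|^{1/2}$.

Over $2r_1\le|x|\le\ep$ the solution is the graph of $v+\ell+w$. Replace this by
\[
\hat v=v+\eta(x/\ep)(\ell+w).
\]
Put $k=H(v)-H(\hat v)$ on $|x|\ge\ep/2$ and $k=0$ elsewhere. Then (1) and (3) hold. On the support of $k$, the derivatives of $w$ of order $l\le2$ are $O(\ep^{13/6-l})$ in the mean. Thus $k=\frac12\Delta(\eta(x/\ep)\ell)+O(\ep^{1/6})$ in the mean, which is (2). Finally, (4) follows for $t\ne0$ from uniqueness, because weak local limits of solutions are solutions, and at $t=0$ from the bound for $\|w\|$.
\end{proof}

\begin{lemma}\label{lem:jacobi}
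In Lemma~\ref{lem:surgery}, suppose that $X$ is a graph over $B_r$ with $\|\nabla^2v\|_{L^{12}(B_r)}\le\Lambda$, where $\ep\le r\le r_0(\Lambda)$. Number the bands $A_j$ of $D_t$ starting from $\rho=r$. If $J\varphi=0$ on the new surface inside $|x|=r$, and $\varphi$ decays at rate $\frac43$, then
\[
\|\varphi\|_{W^{2,2}(A_j)}\le Ce^{-4j/3}\,\bigl\|\Pi\varphi|_{|x|=r}\bigr\|_{W^{3/2,2}(S^1)} .
\]
\end{lemma}

\begin{proof}
This part of the surface is $D_t+Y$, where $\rho^{-1}\|dY\|_{W^{1,12}}=O(r^{1/3})$ on every band. Apply (U) and Lemma~\ref{lem:linear} with $q=2$.
\end{proof}

We now perform the operation at about $\ep^{-2}$ points at once.

\begin{theorem}\label{thm:homog}
Let $f\colon M\to\R^3$ be a smooth immersion of a closed connected oriented surface, and suppose $U=\{H\ne1\}$ is not empty. For small $\ep$ there is a regular body, with all weights $O(\ep^2)$, which contains $M$ minus $O(\ep^{-2})$ disjoint discs. The discs have radius $O(\ep^{5/4})$ and lie within $O(\ep)$ of $U$. On their complement the immersion differs from $f$ by $o(1)$ in $C^1$, and it converges to $f$ smoothly on compact subsets of $M\setminus\overline U$.
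\end{theorem}

\begin{proof}
Let $N_0$ and $dA_0$ belong to $f$. For $X=f+uN_0$ define $\mathcal E(u)$ by
\[
\mathcal E(u)\,dA_0=(H-1)\ip N{N_0}\,dA,
\]
and put $m_0=\mathcal E(0)$. This is half the first variation of $\text{Area}-2\,\text{Volume}$, so it has divergence form. It is therefore a smooth map from a neighbourhood of $0$ in $C^{1,1/2}$ to $\mathcal B=(1-\Delta)C^{1,1/2}$. Note that $L^{12}$ embeds compactly in $\mathcal B$.

The derivative of $\mathcal E$ at $0$ is $-\frac12\Delta$ plus a smooth potential. By unique continuation, a complement to its range has a basis $\psi=(\psi_1,\dots,\psi_l)$ of smooth functions supported in $U$. For $m$ near $m_0$ in $\mathcal B$, the implicit function theorem gives $u(m)$, orthogonal to the kernel, and $c(m)\in\R^l$ with
\[
\mathcal E(u)=m+c\cdot\psi .
\]
For $m=m_0+a\cdot\psi$ the solution is $u=0$, $c=-a$. By elliptic regularity, an $L^{12}$ bound for $m$ gives a $W^{2,12}$ bound for $u$.

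Choose a maximal $5\ep$--separated set $\{p_i\}\subset M$, with Voronoi cells $V_i$. Let $\mathcal C$ be the set of pairs $(m,a)$ such that $m$ is supported in the annuli $\frac\ep3\le\operatorname{dist}(\cdot,p_i)\le\ep$ and
\[
|a|\le\delta,\qquad \|m\|_{L^{12}}\le C_0,\qquad \|m-m_0-a\cdot\psi\|_{\mathcal B}\le\delta' .
\]
Here $\delta'\ll\delta\ll1$ and $C_0$ are independent of $\ep$. The set $\mathcal C$ is convex and weakly compact.

Given $(m,a)\in\mathcal C$, put $X=f+u(m)N_0$ and $a'=a+c(m)$. Then $|a'|\le C\delta'\le\delta$. Apply Lemma~\ref{lem:surgery} to $X$ at each $p_i$ with
\[
t_i=\frac1{\pi\ip N{N_0}(p_i)}\int_{V_i}(m_0+a'\cdot\psi)\,dA_0,
\]
and define $m'\,dA_0=\sum k_i\ip N{N_0}\,dA$. The hypotheses of the lemma hold with $\Lambda$ independent of $\ep$, and $m'$ is supported in the required annuli.

We have $|t_i|\le C\ep^2$ with $C$ independent of $C_0$. So Lemma~\ref{lem:surgery}(2) gives $\|m'\|_{L^{12}}\le C_0$, if first $C_0$ is chosen large and then $\ep$ small. It also gives
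\[
\int_{V_i}(m'-m_0-a'\cdot\psi)\,dA_0=o(\ep^2)
\]
uniformly. Hence $m'-m_0-a'\cdot\psi\to0$ weakly in $L^{12}$, and so in $\mathcal B$, uniformly on $\mathcal C$. Thus $(m,a)\mapsto(m',a')$ maps $\mathcal C$ to itself. The same construction with $X=f$ and $a'=0$ shows that $\mathcal C$ is not empty. The map is weakly continuous, so the Schauder--Tychonoff theorem gives a fixed point.

At a fixed point $c=0$ and $H(X)=1+\sum k_i$. Attaching the ends therefore produces a body. As $\ep\to0$ we have $m-m_0-a\cdot\psi\to0$ in $\mathcal B$, so $a\to0$ and $u\to0$ in $C^{1,1/2}$. Also $t_i=0$ when $V_i$ misses $U$. This gives the convergence statements.

It remains to prove regularity. Suppose there are non--zero decaying Jacobi fields $\varphi$ for a sequence $\ep\to0$. For each $i$ with $t_i\ne0$, let $\omega_i$ be the $L^2$ norm of $\nabla_x^2\varphi$ on $\frac\ep2\le|x|\le\ep$. Since $\Pi$ annihilates affine functions, Lemma~\ref{lem:jacobi} with $r=\ep$ gives
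\[
\rho^{-1}\|\varphi\|_{W^{2,2}(A_j)}\le Ce^{-j/3}\omega_i .
\]
Cut $\varphi$ off between $|x|=2\ep^{5/4}$ and $|x|=\ep^{5/4}$, and transfer it to $X$ by vertical projection. This gives a non--zero function $\tilde\varphi$ on $M$ which vanishes at these $p_i$.

On the bands with $|x|\ge\ep^{5/4}$, the operators $\rho^2J$ of the body and of $X$ differ by $o(1)$. The cut--off contributes $O(\ep^{1/12})\omega_i$ to the $L^2$ norm of $J_X\tilde\varphi$. Since $X$ is bounded in $W^{2,12}$, we have $\sum\omega_i^2\le C\|\tilde\varphi\|^2_{W^{2,2}}$. Hence
\[
\|J_X\tilde\varphi\|_{L^2(M)}=o(1)\,\|\tilde\varphi\|_{W^{2,2}(M)} .
\]
Normalise $\|\tilde\varphi\|_{W^{2,2}}=1$. By elliptic estimates, a subsequence converges uniformly to a non--zero solution of $\Delta\varphi_\infty+V_\infty\varphi_\infty=0$, where $V_\infty\in L^6$ is a weak limit of $|A|^2$. Near a point of $U$ all $t_i$ are non--zero and the $p_i$ become dense. So $\varphi_\infty$ vanishes on an open set. This contradicts unique continuation, which applies because division by a local positive solution, of class $C^1$, gives an equation with bounded coefficients.
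\end{proof}

\section{Firm bodies}

We next add finitely many ends to a body $S$ while prescribing all the forces. Let $p_1,\dots,p_m$ be distinct points of non--zero Gauss curvature, with normals $\nu_j^0$. We take them to lie in the core and outside the support of $\chi$. As $\ep\to0$, suppose we are given old forces $F=F^0+o(1)$, directions $d_j=\nu_j^0+o(1)$ and non--zero weights $t_j=O(\ep^2)$, with
\begin{equation}\label{eq:balanced}
\sum F_i+\sum t_jd_j=0 .
\end{equation}

For small $y\in\K$ put $X_y=X[F^0,y,0]$. Let $p_j(y,\nu)$ be the point near $p_j$ at which $X_y$ has normal $\nu$. Our unknowns are directions $\nu_j$, in balls of radius $\delta'$ about $\nu_j^0$ in charts of $S^2$, and a source $h=\sum h_j$. We regard $h_j$ as a function of normal coordinates of $S$ centred at $p_j'=p_j(y,\nu_j)$. It is supported between the radii $\ep/3$ and $\ep$, and $\|h_j\|_{L^{12}}\le C_0\ep^{1/6}$. The unknowns thus range over a weakly compact convex set.

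Apply Lemma~\ref{lem:surgery} to $X=X[F,y,h]$ at the points $p_j'$ with weights $t_j$, and set
\begin{equation}\label{eq:scheme}
h'=\sum k_j,\qquad \nu_j'=\nu_j+d_j-N_X(p_j').
\end{equation}
Since $X=X_y+o(1)$ in $W^{2,12}$ on the core, $\nu_j'=\nu_j^0+o(1)$. So for large $C_0$ and small $\ep$, \eqref{eq:scheme} is a weakly continuous map of our set to itself. At a fixed point, attaching the ends gives a surface with the prescribed forces and with $H=1+\chi c$. By \eqref{eq:flux} and \eqref{eq:balanced},
\begin{equation}\label{eq:c}
\int\chi c\,N_X\,dA_X=0 .
\end{equation}

\begin{lemma}\label{lem:add}
If $S$ is firm, there is $\delta>0$ with the following property. All data satisfying \eqref{eq:balanced} with $|F-F^0|<\delta$, $|d_j-\nu_j^0|<\delta$ and $0<|t_j|<\delta$ are realised by a firm body.
\end{lemma}

\begin{proof}
Take $\ep=\sqrt\delta$ and $y=0$, and choose a fixed point of \eqref{eq:scheme}. As $c$ is a translation field, \eqref{eq:c} gives $c=0$. We obtain bodies which converge to $S$ smoothly away from the $p_j$ as $\delta\to0$.

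Suppose that along a sequence $\delta\to0$ they carry fields $\varphi\in\K$ which are not translation fields. Subtracting a translation field, we arrange $\int\chi\varphi N=0$. Let $\varphi$ be asymptotic to $\ip{a_j}N$ on the $j$th new end. Fix a small $r$, let $\mathcal A$ be the union of the annuli $r/2\le\operatorname{dist}(\cdot,p_j)\le2r$, and normalise
\[
\|\varphi\|_{L^2(\mathcal A)}+\sum|a_j|=1 .
\]
On $S$, the operator $J$ is injective with closed range on $\{\psi\in\D_0:\int\chi\psi N=0\}$. The resulting estimate persists for the nearby immersions $X$. Applied to $\varphi$ cut off in $\mathcal A$, it bounds $\varphi$ in $\D_0$ outside the annuli. Inside them, Lemma~\ref{lem:jacobi} bounds $\varphi-\ip{a_j}N$.

A subsequence therefore converges smoothly on $S\setminus\{p_j\}$ to a Jacobi field, again called $\varphi$, with the same normalisation and with
\[
\varphi-\ip{a_j}N=O\bigl(\operatorname{dist}(\cdot,p_j)^{4/3}\bigr).
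\]
Its singularities are removable, so it belongs to the space $\K$ of $S$. Firmness and $\int\chi\varphi N=0$ give $\varphi=0$. Then $\ip{a_j}N$ and its differential vanish at $p_j$. As $dN$ is invertible there, $a_j=0$. This contradicts the normalisation.
\end{proof}

Applying this to the unit sphere, and using compactness of the set of configurations of directions, we obtain:

\begin{corollary}\label{cor:sphere}
For every $\vartheta>0$ there is $t_1>0$ such that every balanced system of ends with mutual angles at least $\vartheta$ and weights $0<|t_j|\le t_1$ is realised by a firm body.
\end{corollary}

\begin{theorem}\label{thm:firm}
Every regular body can be smoothly approximated, on any compact subset, by firm bodies. The weights of the old ends converge, and those of the new ends tend to zero.
\end{theorem}

\begin{proof}
After an arbitrarily small deformation of $S$, the force map of Lemma~\ref{lem:moduli} has constant rank near $S$. Its fibre through $S$ is then a manifold with tangent space $\K$. By the uniqueness in Lemma~\ref{lem:source}, this fibre is the family $X_y$, and $c[F^0,y,0]=0$. We restrict $y$ to a complement $\K'$ of the translation fields. If $\K'=0$ there is nothing to prove.

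We first choose the positions and relative weights of the new ends. Take a small disc of positive Gauss curvature far out on an end. On a domain in $S^2$, let $\sigma_y$ be the support function of this part of $X_y$. The eigenvalues of $\nabla^2\sigma_y+\sigma_yI$ are the radii of curvature. So $H=1$ says that
\[
B_y=\nabla^2\sigma_y+(\sigma_y-\tfrac12)I\quad\text{is positive definite, with}\quad\det B_y=\tfrac14 .
\]
Differentiating twice along a line through $0$ in $\K'$ gives
\[
\tr(B^{-1}\dot B)=0,\qquad \tr(B^{-1}\ddot B)=\tr\bigl((B^{-1}\dot B)^2\bigr)\ge0 .
\]
If $\dot B$ vanished on an open set, then $\dot\sigma$ would be linear there. The Jacobi field $\dot y=\dot\sigma\circ N$ would then be a translation field by unique continuation, which is excluded.

For a bump function $\beta\ge0$ consider the linear functional
\[
\sigma\mapsto\int\beta\,\tr\bigl(B_0^{-1}(\nabla^2\sigma+\sigma I)\bigr).
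\]
It annihilates linear functions, and by the above its value on $\sigma_y$ has a nondegenerate minimum at $y=0$. Restrict it to the finite--dimensional space spanned by the linear functions and the first and second $y$--derivatives of $\sigma_y$ at $0$. There it is a combination of evaluations at distinct points $\nu_j^0$, with coefficients $\tau_j\ne0$. Thus $\sum\tau_j\nu_j^0=0$, and
\[
G(y)=\sum\tau_j\sigma_y(\nu_j^0)
\]
has a nondegenerate critical point at $0$. Let $p_j$ be the point of the disc with normal $\nu_j^0$.

We claim that for small $\ep$ every balanced system of forces at distance at most $\ep^3$ from $(F^0,\ep^2\tau_j\nu_j^0)$, with $t_j$ of the sign of $\tau_j$, is realised by a regular body near $S$. Let $\varphi_y=\ip{\partial_yX_y}{N_y}=\partial_y\sigma_y\circ N_y$, a Jacobi field on $X_y$ with values in the dual of $\K'$. Put $I=\int\chi c\,\varphi_y\,dA_y$. We have
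\[
\|h\|_{12}\|h\|_{13/12}=O(\ep^{1/6+24/13})=o(\ep^2).
\]
So \eqref{eq:taylor}, together with \eqref{eq:range} on the body $X_y$, gives
\[
I+\int h\varphi_y\,dA_y=o(\ep^2).
\]
By Lemma~\ref{lem:surgery}(2),
\[
\int h'\varphi_y\,dA_y=\pi\ep^2\Bigl(\sum\tau_j\,\partial_y\sigma_y(\nu_j)+o(1)\Bigr).
\]

Add $y$, in a small ball of radius $\delta$, to the unknowns of \eqref{eq:scheme} by setting
\[
y'=(dG)^{-1}\Bigl(dG(y)+\frac1{\pi\ep^2}\Bigl(I+\int(h-h')\varphi_y\,dA_y\Bigr)\Bigr).
\]
Then $|y'|\le C\max|\nu_j-\nu_j^0|+o(1)$. So for $\delta'\ll\delta$ there is a fixed point, and at fixed points $y\to0$ as $\ep\to0$. At a fixed point $I=0$. With \eqref{eq:c}, this says that $\chi c$ is orthogonal to a small perturbation of a basis of $\K$. Hence $c=0$ and we have a body.

Its regularity follows from the compactness argument of Lemma~\ref{lem:add}, with $a_j=0$ and with $W^{2,12}_{4/3}$ in place of the subspace of $\D_0$ used there. The limit would be a non--zero decaying Jacobi field on $S$. This proves the claim.

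Now fix $\ep$. The fixed points belonging to our closed ball of forces form a compact set. When they converge, the end data converge, the bodies converge smoothly on compact sets, and their ends decay uniformly at rate $\frac75$. So finitely many of the manifolds of Lemma~\ref{lem:moduli} contain all these bodies. By Sard's theorem some system in the ball is a regular value of all their force maps. The body realising it is firm.
\end{proof}

\section{Frameworks}

\begin{definition}
A \emph{framework} is a finite connected graph with the following data:
\begin{itemize}
\item positions $x_v^0\in\R^3$ of the vertices, not all coplanar, and distinct for adjacent vertices;
\item a weight $t_e$ for each edge $e=vw$, whose length and direction we denote by $l_e$ and $d_{vw}$;
\item for each vertex $v$ a firm body $S_v$, whose ends have the weights $t_e$ and directions $d_{vw}$ of the edges at $v$.
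\end{itemize}
Let $K_e$ be the symmetric matrix with eigenvalue $P(t_e)/P'(t_e)$ along $d_{vw}$ and eigenvalue $t_e$ on $d_{vw}^\perp$. The \emph{stiffness} of the framework is the quadratic form
\[
Q(U)=\sum_{e=vw}l_e^{-1}\ip{K_e(U_w-U_v)}{U_w-U_v},\qquad U_v\in\R^3 .
\]
The framework is \emph{nondegenerate} if the kernel of $Q$ consists of the \emph{rigid displacements} $U_v=K(x_v^0)$, with $K$ a Killing field.
\end{definition}

To interpret $Q$, put $\lambda_e=l_e/P(t_e)$. The map $td\mapsto\lambda_eP(t)d$ is a local diffeomorphism. Its inverse $\mathcal F_{vw}$ has derivative $l_e^{-1}K_e$ at $x_w^0-x_v^0$. The resultant forces
\[
\mathcal R_v(x)=\sum_w\mathcal F_{vw}(x_w-x_v)
\]
vanish at $x^0$ and at all its rigid motions. The derivative $-d\mathcal R$ at $x^0$ is the symmetric operator of $Q$. In particular, rigid displacements always lie in the kernel of $Q$.

\begin{theorem}\label{thm:glue}
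For a nondegenerate framework and all large $L$ there is a closed connected CMC surface. After suitable translations, pieces of it converge smoothly to any given compact subset of any $S_v$ as $L\to\infty$.
\end{theorem}

\begin{proof}
We join the bodies by $m_e=\lfloor L\lambda_e\rfloor$ Delaunay periods along each edge. The cut--off procedure is of the kind used in gauge theory \cite{DK}. Let $\mathcal N$ be the orthogonal complement of the rigid displacements, with orthogonal projection $\operatorname{pr}$. The unknowns are:
\begin{itemize}
\item positions $x\in x^0+\mathcal N$ with $|x-x^0|\le\delta$;
\item vectors $\xi_{vw}=-\xi_{wv}$ of length at most $\delta'\ll\delta$;
\item sources $h_v$ of norm at most $1/L$ in $L^{12}_{4/3}(S_v)$. They are supported in the parts $\Theta_e/4-1\le s\le\Theta_e/2$ of the ends, where $\Theta_e=m_eT(t_e)$.
\end{itemize}
Give the ends of $S_v$ the forces $F_{vw}=td=\mathcal F_{vw}(x_w-x_v+\xi_{vw})$, and form the surfaces $Lx_v+X[F_v,0,h_v]$ of Lemma~\ref{lem:source}. Denote the multipliers by $c_v$ and the base points of the ends by $Lx_v+b_{vw}$. The $b_{vw}$ are bounded.

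The two Delaunay surfaces belonging to an edge coincide, with $s$ corresponding to $\Theta_e-s$, provided that $\xi_{vw}$ equals
\[
\xi_{vw}'=L^{-1}\bigl(b_{wv}-b_{vw}+(L\lambda_e-m_e)P(t)d\bigr)=O(1/L).
\]
In any case they are translates of one another, and we identify them in this way.

Let $u_1,u_2$ be the graph functions of the two ends. Let $\beta_1$ be a cut--off function equal to $1$ for $s\le3\Theta_e/4$ and to $0$ for $s\ge3\Theta_e/4+1$, and put $\beta_2(s)=\beta_1(\Theta_e-s)$. Writing $\mathcal H(u)$ for $H-1$ on the normal graph of $u$, put
\[
R=\mathcal H(\beta_1u_1+\beta_2u_2)-\beta_1\mathcal H(u_1)-\beta_2\mathcal H(u_2).
\]
On each band where $\beta_1=\beta_2=1$, this is bounded by a multiple of the product of the norms of $u_1$ and $u_2$, so it is $O(e^{-4\Theta_e/3})$. On the two transition bands it is $O(e^{-\Theta_e})$. Elsewhere it vanishes. Put $h_v'=-R$ on the half of the edge next to $v$, and $h'_w=-R$ on the other half. These contributions have weighted norm $O(e^{-2\Theta_e/3})$, so $\|h_v'\|\le1/L$ for large $L$.

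Next put $\gamma_v=-\pi^{-1}\int\chi_vc_vN\,dA$. Since $S_v$ is firm, $|c_v|\le C|\gamma_v|$. By \eqref{eq:flux},
\[
\gamma=\mathcal R(x)+O(|\xi|+1/L).
\]
By nondegeneracy, $\operatorname{pr}\mathcal R\colon x^0+\mathcal N\to\mathcal N$ is a local diffeomorphism. Put
\[
x'=(\operatorname{pr}\mathcal R)^{-1}\bigl(\operatorname{pr}\mathcal R(x)-\operatorname{pr}\gamma\bigr)=x^0+O(|\xi|+1/L).
\]
The Schauder--Tychonoff theorem gives a fixed point of $(x,\xi,h)\mapsto(x',\xi',h')$. It tends to $(x^0,0,0)$ as $L\to\infty$.

At the fixed point, the graphs of $\beta_1u_1+\beta_2u_2$ join the pieces into a closed connected oriented surface with
\[
H=1+\sum\chi_vc_v .
\]
Moreover $\operatorname{pr}\gamma=0$, so $\gamma_v=K(x_v^0)$ for some Killing field $K$. Apply \eqref{eq:killing} to the Killing field $K(\cdot/L)$. On the support of $\chi_v$ it equals $K(x_v^0)+o(1)|K|$. Hence
\[
\sum|K(x_v^0)|^2=o(1)|K|^2 .
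\]
For large $L$ this forces $K=0$. All $c_v$ then vanish, and the surface is CMC. The convergence follows from Lemma~\ref{lem:source} and elliptic regularity.
\end{proof}

The bodies of Theorem~\ref{thm:homog} have many ends, whose total weight is not small. It is therefore essential that the next constant does not depend on the number of ends.

\begin{theorem}\label{thm:framework}
There is $t_2>0$ such that every firm body $S_0$ with $n\ge1$ ends, all of weight $|t_i|\le t_2$, occurs in a nondegenerate framework.
\end{theorem}

\begin{proof}
Fix four orthonormal bases of $\R^3$ whose twelve axes are distinct. Choose $\vartheta<\pi/6$ such that these axes make angles at least $2\vartheta$ with one another. Put $t_2=t_1/3$, with $t_1$ from Corollary~\ref{cor:sphere}.

\emph{Pairing the ends.} By the Steinitz lemma \cite{GS}, vectors in the unit ball of $\R^3$ with sum zero can be ordered so that all partial sums have length at most $3$. Order the ends $(t_i,d_i)$ of $S_0$ so that the sums $G_k=\sum_{i\le k}t_id_i$ satisfy $|G_k|\le t_1$. Note that $G_0=G_n=0$.

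For $0<k<n$ choose successively one of the four bases, $\mathcal B_k$, which differs from $\mathcal B_{k-1}$ and whose axes make angles at least $\vartheta$ with $d_k$ and $d_{k+1}$. This is possible because these conditions exclude at most three bases. Write $G_k=\sum_{b\in\mathcal B_k}g_{kb}\,b$. For $1\le k\le n$, Corollary~\ref{cor:sphere} gives a firm body $S_k$ with ends
\[
(t_k,-d_k),\qquad (g_{kb},b)\ \ (b\in\mathcal B_k),\qquad (g_{k-1,b},-b)\ \ (b\in\mathcal B_{k-1}),
\]
where zero weights are omitted. The ends of $S_0,\dots,S_n$ now fall into pairs $(t,d)$, $(t,-d)$, and the two members of each pair lie on different bodies. Place all these vertices at the origin.

\emph{Closing each pair.} For each pair choose $l>0$ and unit vectors $e_1,e_2,e_3\perp d$ with sum zero. Introduce the five vertices $\pm ld$ and $le_j$ of a bipyramid. Join the two ends of the pair to $\pm ld$ by edges of weight $t$. Give the six edges from $\pm ld$ to the $le_j$ the weight $-\sqrt2\,t/3$. Give the three equatorial edges the weight $2t/(3\sqrt3)$.

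All five vertices are then balanced, and all angles between their edges are at least $\pi/4$. Corollary~\ref{cor:sphere} provides firm bodies for them. Each has weights of both signs, hence a nodoid end.

At a vertex at the origin, $\det\sum_el_e^{-1}K_e$ is a non--zero polynomial in the independent variables $l_e^{-1}$, because each $K_e$ is invertible. Choose the lengths $l$ distinct and such that none of these determinants vanishes. Let $Q_0$ be the stiffness of the resulting framework.

\emph{Bracing.} Add four vertices $y_1,\dots,y_4$ in general position. Join them to one another and to all vertices of the bipyramids. Five points $x_i$ in general position have an affine relation $\sum\alpha_i=0$, $\sum\alpha_ix_i=0$ with all $\alpha_i\ne0$. The weights $\alpha_i\alpha_j|x_i-x_j|$ on their complete graph are balanced. Apply this to $y_1,\dots,y_4$ together with each bipyramid vertex, and take a generic linear combination. We obtain balanced non--zero weights on all new edges. Multiply them by a small number $\tau>0$.

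By general position, the new directions at any vertex are distinct. At a bipyramid vertex they are also not parallel to the axis of its nodoid end. They are therefore normals at points of non--zero Gauss curvature. For small $\tau$, Lemma~\ref{lem:add} gives firm bodies with the new ends added and the old forces unchanged. At the $y_j$ we apply it to the sphere.

By \eqref{eq:period}, the stiffness is now
\[
Q_\tau=Q_0+\frac{Q_1+o(1)}{\log(1/\tau)},\qquad Q_1(U)=\sum_{\text{new edges}}l_e^{-1}\ip{U_w-U_v}{d_{vw}}^2 .
\]
Suppose $U\in\ker Q_0$ and $Q_1(U)=0$. After subtracting a rigid displacement, $U$ vanishes on the tetrahedron $y_1,\dots,y_4$, and then at every bipyramid vertex. At a vertex $v$ at the origin, $U\in\ker Q_0$ now gives $\sum_el_e^{-1}K_eU_v=0$. So $U=0$.

Thus, modulo rigid displacements, $Q_1$ is positive definite on $\ker Q_0$. The Schur complement of $Q_\tau$ on this kernel is $(Q_1+o(1))/\log(1/\tau)$. The framework is therefore nondegenerate for small $\tau$.
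\end{proof}

\section{Limits of closed surfaces}

\begin{theorem}\label{thm:main}
Let $f\colon M\to\R^3$ be a smooth immersion of a closed connected oriented surface. Let $C\subset M$ be a compact set, possibly empty, near which $H=1$. Let $\delta>0$ and $l\in\mathbb N$. Then there are
\begin{itemize}
\item a domain $M'\subset M$, obtained by removing from $M\setminus C$ finitely many disjoint discs whose diameters and total area are less than $\delta$;
\item a closed connected surface $\hat M\supset M'$ and a CMC immersion $\hat f\colon\hat M\to\R^3$,
\end{itemize}
such that $\hat f$ is $\delta$--close to $f$ in $C^1(M')$ and in $C^l(C)$.
\end{theorem}

\begin{proof}
We may assume that $f$ is not CMC. Theorem~\ref{thm:homog} gives $M'$ and a regular body containing it, which approximates $f$ as required and has weights $|t_i|<t_2$. By Theorem~\ref{thm:firm} we may replace it by a firm body with the same properties. Now apply Theorems~\ref{thm:framework} and~\ref{thm:glue}.
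\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
Choose a compact smooth domain $C'\subset\Sigma$ containing $C$ in its interior. Every component of $C'$ has boundary. For small $r$ the map $f+sN$ immerses $C'\times[-r,0]$. Take its boundary, round off the corners, and join the components by immersed tubes attached away from $C$, respecting orientations. This gives a closed connected oriented immersed surface which agrees with $f$ near $C$. Apply Theorem~\ref{thm:main} to a compact neighbourhood of $C$.
\end{proof}

\begin{corollary}
There is a single sequence of closed connected CMC surfaces in $\R^3$ with the following properties.
\begin{enumerate}
\item Every compact piece of every connected non--compact CMC surface is a smooth limit of pieces of the sequence.
\item Every compact piece of every oriented minimal surface is a smooth limit of pieces of the sequence, dilated by factors tending to infinity.
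\end{enumerate}
\end{corollary}

\begin{proof}
Compact surfaces with boundary have countably many diffeomorphism types, and for each of them the smooth topology on maps is separable and metrisable. Choose a countable dense set of the pieces in (1). Let the $j$th closed surface approximate the disjoint union of the first $j$ of them to within $1/j$ in $C^j$. This gives (1).

On a compact piece of a minimal surface, the Jacobi operator without boundary conditions is surjective, by unique continuation. The piece is therefore a limit of normal graphs of constant mean curvature $s\searrow0$. Scaled by $s$, these are CMC. So (2) follows from (1) by a diagonal argument.
\end{proof}

The connection form of $\nabla^\mu$ is a polynomial in $df$, $N$ and $\mu^{\pm1}$ \cite{CLP}. On a torus its holonomy is abelian and is governed by an algebraic curve. With free genus, no constraint survives in the limit.

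\begin{corollary}
Let $\gamma_1,\dots,\gamma_r$ be based loops on a connected non--compact CMC surface. The holonomies of $\nabla^\mu$ along them are limits, locally uniformly in $\mu\in\C\setminus\{0\}$, of holonomies along based loops on closed CMC surfaces.
\end{corollary}

\begin{rem}
In particular, compact pieces of bubbletons, and of the non--closed $\mu$--Darboux transforms in \cite{CLP}, are approximated by closed CMC surfaces. So are those of the cylinders with vanishing force and torque in \cite{HSS}. This does not decide the question, raised there, of whether a closed surface of positive genus can have vanishing force and torque.
\end{rem}

\begin{rem}
By Alexandrov's theorem the approximating surfaces cannot in general be embedded. No single genus can serve for all $f$, because isolated umbilics persist under approximation and a closed CMC surface of genus $g\geq1$ has at most $4g-4$ of them. Our proof does not decide whether the genus can be kept bounded for each fixed $f$ and $C$.
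\end{rem}

\end{document}
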